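\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Av}{Av}
\title{The Exact Error in the Almost Sure Invariance Principle for Random Piecewise Expanding Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We determine the size and the law of the error in the fiberwise almost sure invariance principle for random piecewise expanding maps with arbitrary ergodic driving. We construct a Brownian motion which stays within $O(\log n)$ of the Birkhoff sums, and for which the error divided by $\sqrt{\log n}$ is asymptotically Gaussian along almost every trajectory. Its variance is $\kappa^2/(24\sqrt3\,\pi\Sigma^4)$, where $\Sigma^2$ and $\kappa$ are the asymptotic second and third cumulants. For each $1<q<\infty$, no coupling has a smaller time-averaged $L^q$ error to leading order, and the minimizer is asymptotically unique.
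\end{abstract}
\maketitle

\section{Introduction}
The aim of this paper is to find the best Brownian approximation of the Birkhoff sums of a random piecewise expanding system. An invertible ergodic transformation $\sigma$ of $(\Omega,\mathcal F,\mathbb P)$ selects maps $f_\omega$ of a space $X$. For fixed $\omega$ we consider the sums $S_n$ of a centered observable along the compositions $f^n_\omega=f_{\sigma^{n-1}\omega}\circ\dots\circ f_\omega$. An almost sure invariance principle (ASIP) places $S_n$ and a Brownian motion on one probability space and bounds their difference.

For the random Lasota--Yorke maps of Buzzi \cite{Buzzi}, under uniform hypotheses, Dragi\v cevi\'c, Froyland, Gonz\'alez-Tokman and Vaienti \cite{DFGV} proved an ASIP with error $O(n^{1/4}\log^\epsilon n)$, $\epsilon>5/4$. They used a theorem of Cuny and Merlev\`ede \cite{CM}. The exponent $1/4$ persists in the extensions to vector observables, to cocycles expanding on average and to sequential systems \cite{DH,DHS,DoH}. More is known for stationary processes. For H\"older observables of a single nonuniformly expanding map with exponential tails, Korepanov \cite{Kor} obtained $o(n^\epsilon)$, and Cuny, Dedecker, Korepanov and Merlev\`ede \cite{CDKM} obtained $O(\log^2n)$. Li and Wu \cite{LW} found sharp conditions for the rate $o(n^{1/p})$ for functions of i.i.d.\ innovations. The benchmark $O(\log n)$ is due to Koml\'os, Major and Tusn\'ady \cite{KMT} for independent summands, and to Merlev\`ede and Rio \cite{MR} for geometrically ergodic Markov chains.

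We reach the rate $O(\log n)$ under the hypotheses of \cite{DFGV}, but our main concern is what lies below it. The logarithm is forced only by rare times. We show that at most times the error can be reduced to the order $\sqrt{\log n}$, we identify its law, and we prove that the resulting constant is the best possible in every time-averaged $L^q$ norm with $1<q<\infty$. One coupling is optimal for all these $q$, and no mixing is required of $\sigma$. To our knowledge the limit law and the constants are new even for independent summands. For the law of a single sum, the third cumulant governs the optimal transport cost by a result of Rio \cite{Rio}.

The proof starts from the reverse martingale of \cite{DFGV}, grouped into blocks of equal variance as in \cite{DoH}. We absorb its increments one at a time into a Brownian past, by means of F\"ollmer's drift \cite{Fol}; see \cite{EMZ} for a related use of that drift. The resulting error is, to leading order, a quadratic form in the Brownian increments. We then move these increments along a flow which nearly preserves the Gaussian measure, in the spirit of \cite{Cru}, until the quadratic form becomes the gradient of a cubic functional. This functional has almost the same value on any two Brownian paths, and optimality follows. The order $\sqrt{\log n}$, the gradient condition and the use of the heat semigroup are modelled on planar matching \cite{AKT,AST}. Moving errors into Gaussian increments, and changes of variables with a small cost in total variation, also appear in \cite{LW}.

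We do not determine the best constant for $q=1$ or for the supremum norm.

\section{Preliminaries and statement of the main result}
\subsection{Preliminaries}
Let $(X,\mathcal B,m)$ be a probability space and let $\mathcal L_\omega$ be the transfer operator of $f_\omega$ with respect to $m$. Put $\mathcal L^{(n)}_\omega=\mathcal L_{\sigma^{n-1}\omega}\circ\dots\circ\mathcal L_\omega$. We assume that $(\omega,x)\mapsto(\mathcal L_\omega\phi_\omega)(x)$ is measurable for every jointly measurable family of integrable functions $\phi_\omega$. We also assume that the following hold for some $C,\lambda>0$ and a.e.\ $\omega$.
\begin{enumerate}
\item[(P1)] $BV\subset L^\infty(m)$ is a Banach space containing the constants, with $\|\phi\|_\infty\le C\|\phi\|_{BV}$ and $\|\phi\phi'\|_{BV}\le C\|\phi\|_{BV}\|\phi'\|_{BV}$.
\item[(P2)] There is a measurable family of probability densities with $\mathcal L_\omega h_\omega=h_{\sigma\omega}$ and $\|h_\omega\|_{BV}+\|1/h_\omega\|_{BV}\le C$.
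\item[(P3)] $\|\mathcal L_\omega^{(n)}\phi\|_{BV}\le Ce^{-\lambda n}\|\phi\|_{BV}$ whenever $\int\phi\,dm=0$.
\end{enumerate}
Every uniformly good family in the sense of \cite{DFGV} has these properties. Indeed, (P1) and (P3) are among the hypotheses there, and (P2) follows from Proposition 1, Lemma 5 and (V8) of that paper. Its hypothesis (H3) is not needed.

Let $d\mu_\omega=h_\omega\,dm$. Let $\psi\colon\Omega\times X\to\mathbb R$ be measurable with $\sup_\omega\|\psi_\omega\|_{BV}<\infty$, and put
\[
\tilde\psi_\omega=\psi_\omega-\int\psi_\omega\,d\mu_\omega,\qquad S_n=\sum_{k<n}\tilde\psi_{\sigma^k\omega}\circ f^k_\omega,\qquad\tau_n^2=\E S_n^2 .
\]
Here $\E$ and $\Pr$ refer to $\mu_\omega$, or to an enlargement of $(X,\mathcal B,\mu_\omega)$. When $\tau_n\to\infty$, we read the sums in the clock given by their variance:
\[
S(t)=S_{n(t)},\qquad n(t)=\min\{n:\tau_n^2\ge t\}.
\]

\subsection{Statement of the main result}
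We write $\mathcal N$ for a standard normal variable.

\begin{theorem}\label{main}
Under the above assumptions the limits $\Sigma^2=\lim\tau_n^2/n$ and $\kappa=\lim\E S_n^3/n$ exist and are constant for a.e.\ $\omega$. Suppose that $\Sigma>0$ and put
\[
\varsigma^2=\frac{\kappa^2}{24\sqrt3\,\pi\,\Sigma^4}.
\]
Then the following hold for $\mathbb P$-a.e.\ $\omega$.

\emph{(i)} An enlargement of $(X,\mathcal B,\mu_\omega)$ carries a standard Brownian motion $B$ such that, almost surely,
\begin{equation}\label{sup}
S_n-B(\tau_n^2)=O(\log n),
\end{equation}
the distribution of $(S(t)-B(t))/\sqrt{\log T}$ for $t$ uniform in $[0,T]$ converges to that of $\varsigma\mathcal N$ as $T\to\infty$, and
\begin{equation}\label{upper}
\lim_{T\to\infty}\frac1{T\log^{q/2}T}\int_0^T|S(t)-B(t)|^q\,dt=\E|\varsigma\mathcal N|^q\qquad\text{for all }q\ge1 .
\end{equation}

\emph{(ii)} Let $B'$ be any standard Brownian motion on any enlargement. Almost surely, $\limsup_n|S_n-B'(\tau_n^2)|/\log n>0$ and
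\begin{equation}\label{lower}
\liminf_{T\to\infty}\frac1{T\log^{q/2}T}\int_0^T|S(t)-B'(t)|^q\,dt\ge\E|\varsigma\mathcal N|^q\qquad\text{for all }q>1 .
\end{equation}

\emph{(iii)} Suppose that $B'$ is defined on the same space as $B$. Almost surely, for every $q>1$, we have $\int_0^T|B-B'|^q\,dt=o(T\log^{q/2}T)$ along any sequence $T\to\infty$ on which the quantity in \eqref{lower} tends to $\E|\varsigma\mathcal N|^q$.
\end{theorem}

\begin{remark}\rm
The case $\Sigma=0$ is the coboundary case of \cite[Theorem 1(i)]{DFGV}. The proof gives a nondecreasing sequence $\theta_n=\tau_n^2+O(1)$ with $\theta_0=0$. The variables $Z_k=B(\theta_{k+1})-B(\theta_k)$ are independent centered Gaussians, and \eqref{sup} gives $S_n-\sum_{k<n}Z_k=O(\log n)$. This is the form of the ASIP used in \cite{DFGV}.
\end{remark}

\begin{remark}\rm
Let $\Omega$ be a point, let $f$ have two full increasing linear branches on $[0,s)$ and $[s,1)$, and let $\psi=\mathbf 1_{[0,s)}$. Then $S_n$ is a centered Bernoulli random walk and $\varsigma^2=(1-2s)^2/(24\sqrt3\,\pi)$. In particular $\varsigma$ need not vanish.
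\end{remark}

\section{The reverse martingale and its first three moments}
Fix a typical $\omega$. Constants $C,c>0$ may change from line to line. Let $\E_k$ denote conditional expectation given $\mathcal T^k=(f^k_\omega)^{-1}\mathcal B$. Let $\mathcal R_k$ be the algebra of variables $\phi\circ f^k_\omega$ with $\phi\in BV$, normed by $\|\phi\|_{BV}$. By duality (see \cite[Lemma 6]{DFGV}),
\[
\E_l(\phi\circ f^k_\omega)=\big(\mathcal L^{(l-k)}_{\sigma^k\omega}(\phi h_{\sigma^k\omega})/h_{\sigma^l\omega}\big)\circ f^l_\omega\qquad(l\ge k).
\]
Hence (P1)--(P3) give
\begin{equation}\label{dec}
\|\E_lY-\E Y\|_{\mathcal R_l}\le Ce^{-\lambda(l-k)}\|Y\|_{\mathcal R_k}.
\end{equation}
In particular $G_n=\E_nS_n$ is centered and bounded in $\mathcal R_n$. Put $N_n=S_n-G_n$ and $A_k=\tilde\psi_{\sigma^k\omega}\circ f^k_\omega+G_k$. Then
\[
M_k:=N_{k+1}-N_k=A_k-\E_{k+1}A_k
\]
is bounded and $\mathcal T^k$-measurable, and $\E_{k+1}M_k=0$. Expanding the powers shows that $\E_{k+1}M_k^2$ and $\E_{k+1}M_k^3$ are bounded in $\mathcal R_{k+1}$. Put $v_k=\E M_k^2$ and $\theta_n=\sum_{k<n}v_k$. By \eqref{dec},
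\[
\E_nN_n^2=\sum_{k<n}\E_nM_k^2=\theta_n+U_n,
\]
where $U_n$ is bounded in $\mathcal R_n$. Likewise $C_k=\E_{k+1}(M_k^3+3M_kU_k)$ is bounded in $\mathcal R_{k+1}$. With $\kappa_k=\E C_k$, induction on $n$ and \eqref{dec} give
\begin{equation}\label{third}
\E_nN_n^3=\sum_{k<n}\E_nC_k=\sum_{k<n}\kappa_k+O(1).
\end{equation}
Since $\E_nN_n=0$ and $\E G_n=0$, we get $\tau_n^2=\theta_n+O(1)$ and $\E S_n^3=\sum_{k<n}\kappa_k+O(1)$.

The sums defining $G_k$ and $U_k$ can be started at time $-\infty$, because $\sigma$ is invertible. By \eqref{dec} this changes them by $O(e^{-\lambda k/2})$ in $BV$. So there are bounded measurable functions $v,\hat\kappa$ on $\Omega$ with
\[
v_k=v(\sigma^k\omega)+O(e^{-\lambda k/2}),\qquad\kappa_k=\hat\kappa(\sigma^k\omega)+O(e^{-\lambda k/2}).
\]
Birkhoff's theorem gives the two limits in Theorem \ref{main}, with $\Sigma^2=\int v\,d\mathbb P$ and $\kappa=\int\hat\kappa\,d\mathbb P$.

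From now on $\Sigma>0$. Take a large constant $\Lambda$, let $k_j=\min\{k:\theta_k\ge j\Lambda\}$, and put
\begin{gather*}
\G_j=\mathcal T^{k_j},\qquad R_j=\Lambda^{-1/2}N_{k_j},\qquad D_j=R_j-R_{j-1},\qquad\beta=\kappa/(\Sigma^2\sqrt\Lambda),\\
V_j=\E(R_j^2\mid\G_j),\qquad K_j=\E(R_j^3\mid\G_j),\qquad D_j^*=\max_{k_{j-1}\le k\le k_j}|N_{k_j}-N_k| .
\end{gather*}
Thus $D_j$ is $\G_{j-1}$-measurable and $\E(D_j\mid\G_j)=0$.

\begin{lemma}\label{blocks}
\emph{(a)} $\E(e^{cD_j^*}\mid\G_j)\le2$, $|V_j-j|\le1/4$ and $|K_j-\E K_j|\le C$.

\emph{(b)} There is a bounded deterministic sequence $(a_j)$ such that
\[
\Big|\E K_j-\sum_{l\le j}a_l\Big|\le C\log\log(j+16),\qquad\sum_{j\le T}|a_j-\beta|=o(T).
\]
\end{lemma}
\begin{proof}
(a) The last two bounds follow from the preceding formulas when $\Lambda$ is large. As $k$ decreases from $k_j$ to $k_{j-1}$, the process $N_{k_j}-N_k$ is a martingale with bounded increments. By \eqref{dec}, its remaining conditional variance is always at most $\Lambda+C$. By Doob's inequality, after any stopping time it moves by more than $2\sqrt{\Lambda+C}$ with conditional probability at most $1/4$. Iteration gives an exponential tail for $D_j^*$.

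(b) The variables
\begin{equation}\label{cj}
\mathfrak c_j:=\E(D_j^3+3D_jV_{j-1}\mid\G_j)=K_j-\E(K_{j-1}\mid\G_j)
\end{equation}
are uniformly bounded by (a), since $V_{j-1}$ may be replaced by $V_{j-1}-(j-1)$. Cut $\mathbb N$ into consecutive cells, where the cell starting at $j$ has length $\lceil\log\log(j+16)\rceil$. On each cell, let $a_j$ be the average of the numbers $\E\mathfrak c_l=\E K_l-\E K_{l-1}$ over that cell. The first bound follows.

Let $e=\hat\kappa-\kappa v/\Sigma^2$, which has mean zero, and let $e_s=s^{-1}\sum_{i<s}e\circ\sigma^i$. For a cell $(j,j']$ we have
\[
\sum_{j<l\le j'}(a_l-\beta)=\Lambda^{-3/2}\sum_{k_j\le k<k_{j'}}e_s(\sigma^k\omega)+O(s).
\]
There are $o(T)$ cells below $T$, and $k_T\sim\Lambda T/\Sigma^2$. Birkhoff's theorem therefore gives $\limsup T^{-1}\sum_{j\le T}|a_j-\beta|\le C\|e_s\|_{L^1(\mathbb P)}$. This tends to zero as $s\to\infty$.
\end{proof}

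\section{Gaussian quadratic forms and negligible errors}
Put $n_i=\lfloor e^{\sqrt i}\rfloor$ and $I_i=(n_i,n_{i+1}]\cap\Z$. Only large $i$ matter. We now drop the index and write
\[
n=n_i,\qquad I=I_i,\qquad L=n^{4/5},\qquad J=\{y\in I:\operatorname{dist}(y,\Z\setminus I)>2L\}.
\]
We have $|I|\asymp n/\log n$ and $\sum_i\log^{-3}n_i<\infty$. So the Borel--Cantelli lemma applies to events of probability $O(\log^{-3}n)$.

We call a random sequence $\mathcal E(x)$ \emph{negligible} if, almost surely, $\mathcal E(x)=O(\log x)$ and $\sum_{x\le T}|\mathcal E(x)|^q=o(T\log^{q/2}T)$ for every $q\ge1$. Below, $\xi=(\xi_k)_{k\in\Z}$ is a sequence of independent standard normal variables.

\begin{lemma}\label{crit}
\emph{(a)} Let $\Gamma$ be events with $\Pr(\Gamma^c)=O(\log^{-3}n)$. Suppose that, for $x\in I$, the norm $\|\mathbf 1_\Gamma\mathcal E(x)\|_p$ is at most $C\log n$ for $p=3\log n$, and at most $C(\log\log n)^2$ for $p=3\log\log n$. Then $\mathcal E$ is negligible. This applies to any sequence with uniform exponential tails.

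\emph{(b)} Let $A,r\ge1$, possibly depending on $n$. Suppose that, for $x\in I$, we have $\|Z(x)\|_2\le A$ and $Z(x)$ is within $O(n^{-10})$ in $L^2$ of a function of $(\xi_k)_{|k-x|\le r}$. Then almost surely $\sum_{x\in I}(Z(x)-\E Z(x))=O(n^\epsilon A\sqrt{nr})$ for every $\epsilon>0$.
\end{lemma}
\begin{proof}
For (a), apply Markov's inequality to $\sum_{x\in I}|\mathcal E(x)|^p$. Off an event of probability $O(\log^{-3}n)$, the first bound gives $\max_I|\mathcal E|\le C\log n$. The second gives $(|I|^{-1}\sum_I|\mathcal E|^p)^{1/p}\le C(\log\log n)^2$, with $p\to\infty$. For (b), the variance of the sum is $O(A^2nr)$, and Chebyshev's inequality applies.
\end{proof}

Write $\nabla\varphi(x)=\varphi(x+1)-\varphi(x)$, and let $\nabla^2$ be the centered second difference. For $u=\langle\varphi,z\rangle=\sum_k\varphi(k)z_k$, put
\[
\wick{u^2}=u^2-|\varphi|^2,\qquad\wick{u^3}=u^3-3|\varphi|^2u,
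\]
where $|\varphi|$ is the $\ell^2$ norm. We consider families of probability vectors $\varphi_{y,r}$ on $\Z$, indexed by $y\in\Z$ and $r\ge1$. They are Lipschitz in $r$, they start at $\varphi_{y,1}=\delta_y$, and with $\Phi_{y,r}(x)=\sum_{k\le x}\varphi_{y,r}(k)$ they satisfy
\begin{equation}\label{adm}
\varphi_{y,r}(x)+|\partial_r\Phi_{y,r}(x)|\le Cr^{-1}e^{-c|x-y|/r},\qquad\sum_x|\nabla\varphi_{y,r}(x)|\le C/r .
\end{equation}
Given a bounded weight $a(y,r)$, define
\begin{equation}\label{Q}
Q(x;z)=-\frac12\sum_y\int_1^\infty a(y,r)\,\partial_r\Phi_{y,r}(x)\,\wick{\langle\varphi_{y,r},z\rangle^2}\,dr .
\end{equation}
We use two families.

The \emph{box family} is $\varphi_{y,r}(k)=r^{-1}\operatorname{Leb}([k-1,k]\cap[y-r,y])$. For it, $\partial_r\Phi_{y,r}(x)=(y-x)r^{-2}\mathbf 1_{\{0<y-x<r\}}$.

The \emph{heat family} is $\varphi_{y,r}=g_t^y=g_t(\cdot-y)$ with $t=r^2-1$, where $\partial_tg_t=\frac12\nabla^2g_t$ and $g_0=\delta_0$. For it, $\partial_t\Phi_{y,r}(x)=\frac12\nabla g_t(x-y)$. Shifting the contour by $i/r$ in $g_t(x)=\frac1{2\pi}\int_{-\pi}^\pi e^{i\vartheta x-t(1-\cos\vartheta)}d\vartheta$ gives
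\begin{equation}\label{heat}
|\nabla^lg_t(x)|\le Cr^{-l-1}e^{-|x|/r}\qquad(l=0,1,2),
\end{equation}
and \eqref{adm} follows. For $x\in I$ and $0\le\alpha\le\alpha'\le1$ we put
\begin{equation}\label{H}
H_{\alpha,\alpha'}(x;z)=-\frac14\sum_{y\in\Z}\int_{n^\alpha}^{n^{\alpha'}}\nabla g_t(x-y)\,\wick{\langle g_t^y,z\rangle^2}\,dt,\qquad H=H_{0,1}.
\end{equation}

\begin{lemma}\label{quad}
\emph{(a)} The matrix of the quadratic form \eqref{Q} has operator norm at most $C$. For $p\ge2$,
\[
\|Q(x;\xi)\|_p\le C\big(\sqrt{p\tr(x)}+p\big),\qquad\tr(x):=\sum_y\int|a(y,r)\,\partial_r\Phi_{y,r}(x)|\,\frac{dr}r .
\]
If $a$ vanishes unless $r_1\le r\le r_2$, then $\tr(x)\le C\log(r_2/r_1)$.

\emph{(b)} Take the box family and $a(y,r)=e_y\mathbf 1_{\{r\le L\}}$ for $y\in I$, where $(e_y)$ is bounded and $\sum_{y\le T}|e_y|=o(T)$. Then $Q(\cdot\,;\xi)$ is negligible.
\end{lemma}
\begin{proof}
(a) By \eqref{adm}, $\varphi_{y,r}(k)\le Cr^{-1}e^{c|x-y|/4r}e^{-c|k-x|/4r}$. So for $z\in\ell^2$,
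\begin{align*}
\sum_y\int_1^\infty|\partial_r\Phi_{y,r}(x)|\langle\varphi_{y,r},z\rangle^2dr
&\le C\int_1^\infty\Big(\sum_ke^{-c|k-x|/4r}|z_k|\Big)^2\frac{dr}{r^2}\\
&\le C\sum_{k,k'}\frac{|z_kz_{k'}|}{1+|k-x|+|k'-x|}\le C|z|^2,
\end{align*}
by Hilbert's inequality. Since $|\varphi_{y,r}|^2\le C/r$, the trace norm is at most $C\tr(x)$. Hence the squared Hilbert--Schmidt norm is also at most $C\tr(x)$. A centered Gaussian quadratic form with matrix $A$ has $L^p$ norm at most $C(\sqrt p\|A\|_{HS}+p\|A\|)$, which gives the moment bound. The last assertion follows from $\sum_y|\partial_r\Phi_{y,r}(x)|\le C$.

(b) Part (a) with $p=3\log n$ gives $Q(x)=O(\log x)$ almost surely. For $q\ge2$ it gives $\E|Q(x)|^q\le C_q(1+\tr(x))\log^{q/2-1}n$. Moreover $\sum_{x\le T}\tr(x)\le C\log T\sum_{y\le2T}|e_y|=o(T\log T)$. Now apply Lemma \ref{crit}(b) to $|Q(x)|^q$ with $r=CL$.
\end{proof}

\section{Construction of the coupling}
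For a Brownian motion $B$, extended to negative times, we always write $\xi_k=B(k)-B(k-1)$. The goal of this section is the following expansion.

\begin{proposition}\label{expansion}
After adjoining independent randomness, there is a Brownian motion $B$ such that $R_x-B(x)-\beta H(x;\xi)$ is negligible.
\end{proposition}

\subsection{Absorbing one increment}
Let $\zeta$ satisfy $\E\zeta=0$, $\E\zeta^2=2$, $\E\zeta^3=\mathfrak c$ and $\E e^{2\eta_0|\zeta|}\le2$. Let $(Y_s)_{s\ge2}$ be a Brownian motion started from $Y_2=\zeta$. Denote by $\rho_s$ the density of $Y_s$ and by $\gamma_s$ the $N(0,s)$ density. For $s\ge3$ and a given $L\ge3$, put
\[
b_s=\Big(\log\frac{\rho_s}{\gamma_s}\Big)',\qquad d(s)=s\int_{s\wedge L}^Lb_r(Y_r)\,\frac{dr}r .
\]

\begin{lemma}\label{step}
The following hold, with constants depending only on $\eta_0$.

\emph{(a)} There is a standard Brownian motion $(W_s)_{s\ge0}$ such that, with probability at least $1-CL^{-3/2}$, we have $W_s=Y_s-d(s)$ for all $s\ge3$.

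\emph{(b)} If $|y|\le\eta_0(s-2)$, then $\big|b_s(y)-\mathfrak c\,(y^2-s)/(2s^3)\big|\le Cs^{-1}(|y|/s+s^{-1/2})^3$.

\emph{(c)} $\|b_s(Y_s)\|_p\le Cp$ for $p\ge2$, and $\Pr(|Y_r|>\eta_0(r-2)\text{ for some }r\ge s)\le Ce^{-cs}$.
\end{lemma}
\begin{proof}
(a) On paths restricted to $[s,\infty)$, the law of $Y$ has density $\rho_s(y_s)/\gamma_s(y_s)$ with respect to Wiener measure. Under Wiener measure $u\mapsto uy_{1/u}$ is a Brownian motion, and these densities form a positive martingale in its filtration. By Girsanov's theorem, $uY_{1/u}$ has drift $u^{-1}b_{1/u}(Y_{1/u})$. The integral of this drift from $1/L$ to $1/s$ equals $d(s)/s$. So, given its restriction to $[L,\infty)$, the process $Y-d$ on $[3,\infty)$ has the same conditional law as Brownian motion.

Accept $Y-d$ with probability $\min\{1,\gamma_L(Y_L)/\rho_L(Y_L)\}$. Otherwise draw a path from the normalized remainder of Wiener measure. Fill in $[0,3]$ by an independent Brownian bridge. The probability of rejection is $\frac12\|\rho_L-\gamma_L\|_1$. The two densities are convolutions of $\gamma_{L-2}$ with laws having the same first two moments. By Taylor's formula, their distance is at most $C\|\gamma_{L-2}'''\|_1\le CL^{-3/2}$.

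(b) Put $t=s-2$, $\eta=y/t$ and $\Psi(\eta,u)=\log\E e^{\eta\zeta-u\zeta^2/2}$. Then $\rho_s(y)=\gamma_t(y)e^{\Psi(\eta,1/t)}$, so
\[
b_s(y)=-2\eta/s+t^{-1}\partial_\eta\Psi(\eta,1/t).
\]
The derivatives of $\Psi$ are bounded for $|\eta|\le\eta_0$ and $0\le u\le1$. Taylor's formula gives $\partial_\eta\Psi=2\eta+\frac{\mathfrak c}2(\eta^2-u)+O((|\eta|+\sqrt u)^3)$. Substituting, and using $1/t-1/s=O(s^{-2})$, proves (b).

(c) We have $b_s(Y_s)=Y_s/s-\E(Y_s-\zeta\mid Y_s)/t$, which gives the first bound. The second follows from the exponential tail of $\zeta$ and the probability that Brownian motion crosses a line.
\end{proof}

\subsection{A first coupling}
For $x\in I$, let $Q^{(1)}$ be the form \eqref{Q} for the box family with weight $\mathbf 1_{\{y\in J,\ r\le L\}}$.

\begin{proposition}\label{first}
There is a Brownian motion $B$ such that $R_x-B(x)-\beta Q^{(1)}(x;\xi)$ is negligible.
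\end{proposition}
\begin{proof}
\emph{Step 1: construction.} Put $L_j=\max\{3,n_i^{4/5}\}$ for $j\in I_i$, and $L_j=3$ for the initial indices. We define standard Brownian motions $W^j$, each independent of $\G_j$. Start with any such $W^0$. Given $W^{j-1}$, put
\[
Y^j_s=D_j+W^{j-1}_{s-(V_j-V_{j-1})},\qquad s\ge2 .
\]
We have $V_j=\E(V_{j-1}+D_j^2\mid\G_j)$. So, conditionally on $\G_j$, the variable $Y^j_2$ has mean $0$, variance $2$ and third moment $\mathfrak c_j$ as in \eqref{cj}. It has uniform exponential moments by Lemma \ref{blocks}, and the later increments of $Y^j$ form an independent Brownian motion. Apply Lemma \ref{step} conditionally on $\G_j$, with $L=L_j$. This defines $b^j$, $d_j$ and $W^j$. We say that step $j$ \emph{succeeds} if $W^j=Y^j-d_j$ on $[3,\infty)$.

Put $B^j(u)=R_j-W^j_{V_j-u}$ for $u\le j-1$. This process has Brownian increments. If step $j$ succeeds, then
\begin{equation}\label{update}
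B^j(u)=B^{j-1}(u)+d_j(V_j-u)\qquad(u\le j-4).
\end{equation}
Since $\sum_jL_j^{-3/2}<\infty$, only finitely many steps fail. Since $d_j=0$ beyond $L_j=o(j)$, the sequence $B^j$ is eventually constant on each half-line $(-\infty,u]$. Its limit $B$ has Brownian increments. The random constant $B(0)$ is negligible, and we subtract it at the end.

\emph{Step 2: bounds on one displacement.} Fix a large constant $A$. Let $\Gamma$ be the event that all steps $j\ge n/2$ succeed, and that $|Y^j_s|\le\eta_0(s-2)$ for $n/2\le j\le2n$ and $s\ge A\log n$. Then $\Pr(\Gamma^c)\le Cn^{-1/5}$. We consider the two cases
\[
p=3\log n,\ \ \ell=\lceil A\log n\rceil\qquad\text{and}\qquad p=3\log\log n,\ \ \ell=\lceil p^2\rceil .
\]
Write $\|\cdot\|$ for the $L^p$ norm on $\Gamma$. The bounds below also hold with $p$ replaced by a fixed multiple of $p$, and we use this when applying H\"older's inequality. By Lemma \ref{crit}(a), errors of norm $C\sqrt{p\ell}$ are negligible. All steps $j$ that contribute below lie in $[n/2,2n]$.

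For $s\ge\ell$ we have $\|Y^j_s\|\le C\sqrt{ps}$, and
\begin{equation}\label{score}
\Big\|b^j_s(Y^j_s)-\frac{\mathfrak c_j}{2s^3}\big((Y^j_s)^2-s\big)\Big\|\le Cp^{3/2}s^{-5/2}.
\end{equation}
On $\{|Y^j_s|\le\eta_0(s-2)\}$ this is Lemma \ref{step}(b). In the first case that event contains $\Gamma$. In the second case its complement contributes at most $Cpe^{-cs/p}\le Cs^{-5/2}$, by Lemma \ref{step}(c) and $s\ge p^2$. It follows that $\|b^j_s(Y^j_s)\|\le Cp/s^2$, and so
\begin{equation}\label{dj}
\|d_j(s)\|\le Cp/s,\qquad\|d_j'(s)\|\le Cp/s^2\qquad(s\ge\ell).
\end{equation}

\emph{Step 3: comparison of $Y^j$ with the limit.} Let $U_{j,r}=r\langle\varphi_{j,r},\xi\rangle$ for the box family. We claim that, for $\ell\le r\le L_j$,
\begin{equation}\label{compare}
\|Y^j_r-U_{j,r}\|\le C\sqrt{p\ell}\,(r/\ell)^{1/4}.
\end{equation}
Put $u=j-r$ and $u'=j-\ell$. Up to errors of norm $C\sqrt p$, we have $Y^j_r=R_j-B^j(u)$ and $U_{j,r}=B(j)-B(u)$. For the first of these we use \eqref{dj} and the independence of $W^j$ and $V_j$. Both $R_j-B^j(u')$ and $B(j)-B(u')$ have norm at most $C\sqrt{p\ell}$. By \eqref{update} and \eqref{dj}, the increments of $B$ and $B^j$ over $[u,u']$ differ in norm by at most
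\[
\sum_{j'>j}\int_{j'-u'-1}^{j'-u+1}\frac{Cp}{s^2}\,ds\le Cp\log(2r/\ell).
\]
This proves \eqref{compare}. Since $\E U_{j,r}^2=r+O(1)$, the bounds \eqref{score} and \eqref{compare} give
\begin{equation}\label{score2}
\Big\|b^j_r(Y^j_r)-\frac{\mathfrak c_j}{2r^3}\,\wick{U_{j,r}^2}\Big\|\le Cp\,r^{-2}(\ell/r)^{1/4}.
\end{equation}

\emph{Step 4: summation.} For $x\in I$ we have, on $\Gamma$,
\[
R_x-B(x)=\big(R_x-R_{x+\ell}+W^{x+\ell}_{V_{x+\ell}-x}\big)-\sum_{j>x+\ell}d_j(V_j-x).
\]
The bracket has norm at most $C\sqrt{p\ell}$, by Bernstein's inequality for martingales and Lemma \ref{blocks}(a). By \eqref{dj}, replacing $V_j$ by $j$ in the sum costs $O(1)$. Inserting \eqref{score2} costs $C\int_\ell^\infty p(\ell/r)^{1/4}dr/r\le Cp$. Up to an error of norm $C\sqrt{p\ell}$, we therefore have
\begin{equation}\label{sum}
R_x-B(x)=-\frac12\int_\ell^\infty\sum_j\mathfrak c_j\Theta_{j,r}\,\frac{dr}{r^4},\qquad\Theta_{j,r}=(j-x)\,\wick{U_{j,r}^2}.
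\end{equation}
Here $j$ runs over the interval defined by $\ell<j-x<r\le L_j$.

We next replace $\mathfrak c_j$ by $a_j$. By \eqref{cj}, $\mathfrak c_j$ is the sum of $K_j-K_{j-1}$ and the bounded reverse martingale difference $K_{j-1}-\E(K_{j-1}\mid\G_j)$. Let $l\ge p$. By Lemma \ref{blocks} and Azuma's inequality, the sum of $\mathfrak c_j-a_j$ over an interval of length at most $l$ has norm at most $C\sqrt{pl}$. We also have
\[
\|\Theta_{j,r}\|\le Cpr^2,\qquad\|\Theta_{j,r}-\Theta_{j',r}\|\le Cpr^2\sqrt{l/r}\quad(|j-j'|\le l\le r).
\]
Cut the range of $j$ into intervals of length about $l=\sqrt{pr}$, and freeze $\Theta_{j,r}$ on each. This gives
\[
\Big\|\sum_j(\mathfrak c_j-a_j)\Theta_{j,r}\Big\|\le Cpr^3\big(\sqrt{p/l}+\sqrt{l/r}\big)\le Cpr^3(p/r)^{1/4}.
\]
So the replacement changes \eqref{sum} by at most $Cp$ in norm.

The result is the box form with weight $a_y\mathbf 1_{\{r\le L_y\}}$, without the terms $y\le x+\ell$. Those terms have $\tr(x)\le C\log\ell$, so Lemma \ref{quad}(a) lets us restore them at cost $C\sqrt{p\ell}$. Finally, Lemma \ref{quad}(b) applies to $e_y=a_y-\beta\mathbf 1_J(y)$, by Lemma \ref{blocks}(b) and $|I\setminus J|=o(|I|)$.
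\end{proof}

\subsection{Correction by a flow}
\begin{proof}[Proof of Proposition \ref{expansion}]
Start from $B$ and $\xi$ as in Proposition \ref{first}. Put $r_*=\sqrt n\log^3n$. For $y\in J$ and $r\le r_*$, modify the heat family by moving the mass outside $I$ to the nearest endpoint of $I$. This mass is smaller than any power of $1/n$, and \eqref{adm} still holds. Let $Q^{(2)}$ be the corresponding form with weight $\mathbf 1_{\{y\in J,\ r\le r_*\}}$.

Both $Q^{(1)}$ and $Q^{(2)}$ depend only on $z\in\mathbb R^I$, and both vanish at $x=n_i$ and $x=n_{i+1}$. Define a vector field $w$ on $\mathbb R^I$ by
\[
\sum_{n<k\le x}w_k(z)=\beta\big(Q^{(1)}-Q^{(2)}\big)(x;z).
\]
Let $\gamma$ be the standard Gaussian measure on $\mathbb R^I$, and put $\delta w=\langle w,z\rangle-\operatorname{div}w$. A direct computation gives
\[
\delta\big(\partial_r\varphi\ \wick{\langle\varphi,z\rangle^2}\big)=\tfrac13\,\partial_r\wick{\langle\varphi,z\rangle^3}.
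\]
Both families start at $\delta_y$, so the terms at $r=1$ cancel and
\[
\delta w=\frac\beta6\sum_{y\in J}\Big(\wick{\langle\varphi^{(2)}_{y,r_*},z\rangle^3}-\wick{\langle\varphi^{(1)}_{y,L},z\rangle^3}\Big).
\]
For either family at scale $r$, the sum over $y$ has variance $6\sum_{y,y'}\langle\varphi_{y,r},\varphi_{y',r}\rangle^3\le Cn/r^2$. Hence $\|\delta w\|_{L^1(\gamma)}\le C\log^{-3}n$.

Let $z(t)$ solve $\dot z=w(z)$ with $z(0)=\xi|_I$, and put $\Pi_t=\exp(-\int_0^t|\delta w(z(s))|\,ds)$. We have $\frac{d}{dt}|z|^2/2=\delta w+\operatorname{div}w$, and $\operatorname{div}w$ is linear in $z$. So $\Pi_t$ tends to zero at an explosion time, and we set $\Pi_t=0$ afterwards. The Jacobian of the flow with respect to $\gamma$ is $\exp(-\int_0^t\delta w)\ge\Pi_t$. Therefore $\E[\Pi_tF(z(t))]\le\int F\,d\gamma$ for every $F\ge0$. In particular,
\[
1-\E\Pi_1=\int_0^1\E\big[\Pi_t|\delta w(z(t))|\big]\,dt\le C\log^{-3}n .
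\]
Let $\Gamma$ be the event that an independent uniform variable is less than $\Pi_1$. Then $\Pr(\Gamma^c)\le C\log^{-3}n$, and
\begin{equation}\label{dom}
\Pr(\Gamma,\ z(t)\in\cdot\,)\le\gamma\qquad(0\le t\le1).
\end{equation}
Put $\xi'=z(1)$ on $\Gamma$. On $\Gamma^c$, draw $\xi'$ from the normalized remainder of $\gamma$. Do this independently on all late blocks, and complete $\xi'$ to a Brownian motion $B'$.

The flow preserves the sum over $I$, and $\Gamma$ occurs for all late blocks. So there is a random constant $c_0$ such that, eventually,
\begin{equation}\label{move}
B'(x)-B(x)=c_0+\beta\int_0^1\big(Q^{(1)}-Q^{(2)}\big)(x;z(t))\,dt .
\end{equation}

We show that both forms are nearly constant along the flow. Norms are taken on $\Gamma$, and $p\le6\log n$. By \eqref{dom} and Lemma \ref{quad}, the partial sums of $z(t)-\xi$ have $L^p$ norm at most $C\log n$. Summation by parts and \eqref{adm} give
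\[
\|\langle\varphi_{y,r},z(t)-\xi\rangle\|_p\le Cr^{-1}\log n,\qquad\|\langle\varphi_{y,r},z(t)\rangle\|_p\le C\sqrt{r^{-1}\log n}.
\]
Let $Q$ be either form and let $p\le3\log n$. The scales $r\ge\log^3n$ contribute at most $C\log^{3/2}n\int_{\log^3n}^\infty r^{-3/2}dr\le C$ to $\|Q(x;z(t))-Q(x;\xi)\|_p$. By \eqref{dom} and Lemma \ref{quad}(a), the smaller scales contribute at most $C(p+\log\log n)$. By Lemma \ref{crit}(a), the right side of \eqref{move} is $\beta Q^{(1)}(x;\xi)-\beta Q^{(2)}(x;\xi')$ up to a negligible error. Hence $R_x-B'(x)-\beta Q^{(2)}(x;\xi')$ is negligible.

It remains to compare $Q^{(2)}$ with $H$. The times $t\in[0,1]\cup[n,r_*^2]$ have $\tr(x)\le C\log\log n$, so they are negligible. The sites $y\notin J$ contribute more than $O(n^{-10})$ only at $O(L)$ points $x\in I$. There their contribution is almost surely $O(\log n)$, so they too are negligible. Renaming $B'$ as $B$ completes the proof.
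\end{proof}

\section{Proof of the main theorem}
We need two facts about the Gaussian field $H$. For $x\in I$, a bar denotes division by $\sqrt{\log n}$. Let $(\mathsf W_\alpha)_{0\le\alpha\le1}$ be a Brownian motion with $\E\mathsf W_1^2=c_*:=1/(24\sqrt3\,\pi)$.

\begin{lemma}\label{law}
Fix finitely many pairs $\alpha\le\alpha'$. Almost surely, the empirical distribution over $x\in I$ of the vector $(\bar H_{\alpha,\alpha'}(x;\xi))$ converges, with all moments, to the law of $(\mathsf W_{\alpha'}-\mathsf W_\alpha)$.
\end{lemma}
\begin{proof}
We have $\E\,\wick{\langle g^y_t,\xi\rangle^2}\,\wick{\langle g^{y'}_{t'},\xi\rangle^2}=2g_{t+t'}(y-y')^2$. So the covariance of two fields \eqref{H} at the same point is $\frac18\iint\chi(t+t')\,dt\,dt'$, taken over their two ranges of $t$, where
\[
\chi(u)=-\sum_y\nabla^2g_u(y)\,g_u(y)^2 .
\]
By Fourier inversion and \eqref{heat},
\[
\lim_{u\to\infty}u^2\chi(u)=-\int\gamma_1''\gamma_1^2=\int(1-y^2)\gamma_1(y)^3\,dy=\frac1{3\sqrt3\,\pi}.
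\]
The integral of $(t+t')^{-2}$ over $[n^\alpha,n^{\alpha'}]^2$ is $(\alpha'-\alpha)\log n+O(1)$. Over a product of two nonoverlapping ranges it is $O(1)$. Thus the covariances converge to those of $\mathsf W$.

By Lemma \ref{quad}(a), each linear combination of the $\bar H_{\alpha,\alpha'}(x)$ is a quadratic form with bounded variance and operator norm $O(\log^{-1/2}n)$. Its cumulants of order at least three therefore tend to zero. Hence all joint moments converge, and they do not depend on $x$. By \eqref{heat}, Lemma \ref{crit}(b) applies to each monomial with $r=n^{3/5}$. So the empirical moments converge almost surely.
\end{proof}

\begin{lemma}\label{orth}
Let $B,B'$ be any two Brownian motions on one probability space, and put $\Delta=B'-B$. Let $0<\alpha<\alpha'<\alpha''\le1$ and $1<q\le2$, and let $F$ be bounded and Lipschitz. There is $\delta>0$ such that, almost surely for large $n$,
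\[
\Big|\sum_{x\in I}F\big(\bar H_{\alpha'',1}(x;\xi)\big)\,H_{\alpha,\alpha'}(x;\xi)\,\Delta(x)\Big|\le n^{-\delta}\sum_{x\in I}\big(1+|\Delta(x)|^q\big).
\]
\end{lemma}
\begin{proof}
Call a quantity \emph{small} if it obeys a bound of this form. Write $\lesssim$ for inequalities up to powers of $\log n$, and $|\Delta|_q$ for the norm in $\ell^q(I)$. By \eqref{heat}, the kernels may be cut off at distance $L/2$ with errors $O(n^{-10})$, which we omit.

Let $\xi'$ be the increments of $B'$, and put
\[
u=\langle g^y_t,\xi\rangle,\qquad u'=\langle g^y_t,\xi'\rangle,\qquad\eta=u'-u=-\sum_x\nabla g_t(x-y)\Delta(x).
\]
Almost surely, the increments of $B$ and $B'$ over integer intervals of length $l$ in $[0,2n]$ are $O(\sqrt{l\log n})$. Summation by parts, \eqref{heat} and Young's inequality give, for $1\le t\le n$,
\begin{equation}\label{ueta}
|u|+|u'|\lesssim t^{-1/4},\qquad\sum_y|\eta|^s\le Ct^{-s/2}|\Delta|_s^s\quad(s=1,q).
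\end{equation}
In the sum, $y$ ranges over the points within distance $L$ of $J$.

Consider the functional
\[
\mathcal C(z)=\sum_{y\in J}F_y(z)P_y(z),\qquad F_y(z)=F\big(\bar H_{\alpha'',1}(y;z)\big),\qquad P_y(z)=\int_{n^\alpha}^{n^{\alpha'}}\wick{\langle g^y_t,z\rangle^3}\,dt .
\]
For $z=\xi$ and $z=\xi'$ we have $P_y(z)\lesssim n^{\alpha'/4}$ in absolute value, both almost surely and in $L^2$. Apply Lemma \ref{crit}(b) with $r=n^{1/2+\epsilon}$. It shows that both $\mathcal C(\xi)$ and $\mathcal C(\xi')$ are within $O(n^{(3+\alpha')/4+2\epsilon})$ of their common mean. Since $\alpha'<1$, the difference $\mathcal C(\xi')-\mathcal C(\xi)$ is small. This step uses only the two marginal laws.

We now expand that difference. By \eqref{ueta} and $\sum_y|\nabla g_t(y)|\le Ct^{-1/2}$,
\[
\sum_{y\in J}|F_y(\xi')-F_y(\xi)|\,|P_y(\xi')|\lesssim n^{\alpha'/4}|\Delta|_1\int_{n^{\alpha''}}^\infty t^{-5/4}dt\lesssim n^{(\alpha'-\alpha'')/4}|\Delta|_1,
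\]
which is small. Next, $\wick{u'^3}-\wick{u^3}=3\,\wick{u^2}\,\eta+\eta^2(2u+u')$. By \eqref{ueta}, $|\eta^2(2u+u')|\lesssim|\eta|^qt^{-(3-q)/4}$. So the last term contributes
\[
\lesssim|\Delta|_q^q\int_{n^\alpha}^\infty t^{-(3+q)/4}dt\lesssim n^{-\alpha(q-1)/4}|\Delta|_q^q,
\]
which is small. It follows that the remaining term
\begin{equation}\label{lin}
-3\sum_{x\in I}\Delta(x)\sum_{y\in J}F_y(\xi)\int_{n^\alpha}^{n^{\alpha'}}\nabla g_t(x-y)\,\wick{u^2}\,dt
\end{equation}
is small.

By \eqref{heat} and \eqref{ueta}, $|F_y(\xi)-F_x(\xi)|\lesssim|x-y|\,n^{-\alpha''/2}$. Since $\sum_y|y\nabla g_t(y)|\le C$, replacing $F_y$ by $F_x$ in \eqref{lin} costs $\lesssim n^{(\alpha'-\alpha'')/2}|\Delta|_1$. Replacing $y\in J$ by $y\in\Z$ affects only $O(L)$ points $x$, and changes the coefficient of $\Delta(x)$ there by $\lesssim1$. This is small by H\"older's inequality. After these two changes, \eqref{lin} is $12$ times the sum in the statement.
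\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The two limits were obtained in Section 3. Let $B$ be given by Proposition \ref{expansion}. The Brownian motion of the theorem is $t\mapsto\sqrt\Lambda B(t/\Lambda)$, and we rescale $B'$ in the same way.

Let $t\in[\Lambda x,\Lambda(x+1))$. If $k=n(t)$, or if $\tau_k^2=t$, then $|\theta_k-t|\le C$. Hence $k_{x-1}\le k\le k_{x+2}$, and
\[
|S_k-\sqrt\Lambda R_x|\le C(1+D_x^*+D_{x+1}^*+D_{x+2}^*).
\]
This bound has uniform exponential tails, and so do the oscillations of $B$ and $B'$ on $[x,x+1]$. They are therefore negligible. Consequently, up to negligible errors and the factor $\sqrt\Lambda$, the two approximation errors are the step functions with values
\[
\beta H(x)\qquad\text{and}\qquad\beta H(x)-\Delta(x)
\]
on $[x,x+1)$, where $\Delta=B'-B$. Note that $\Lambda\beta^2c_*=\varsigma^2$.

(i) Lemma \ref{quad}(a) with $p=3\log n$ gives $H(x)=O(\log x)$ almost surely, which proves \eqref{sup}. Let $\Av_T$ denote the average over the union of the blocks contained in $[T/\log T,T]$. On these blocks $\log n\sim\log T$. The rest of $[0,T]$ has measure $o(T)$. By Lemma \ref{law}, it contributes $o(T\log^{q/2}T)$ to the integral of $|H|^q$. The limit law and \eqref{upper} now follow from Lemma \ref{law}.

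(ii) Our construction uses only the point of $X$ and independent randomness. So we may carry it out on a further enlargement of the space of $B'$. Fix $q>1$ and let $q'$ be the conjugate exponent. It suffices to consider a sequence $T\to\infty$ along which $\Av_T|\beta\bar H-\bar\Delta|^q$ is bounded. Then $\Av_T|\bar\Delta|^q$ is bounded as well. We claim that
\begin{equation}\label{key}
\Av_T\big(\phi(\bar H)\bar\Delta\big)\to0,\qquad\phi(y)=|y|^{q-1}\operatorname{sgn}y .
\end{equation}

First let $\phi$ be odd, smooth and compactly supported, and put $F_\alpha(y)=\E\phi'(y+\mathsf W_\alpha)$. Since $\E\phi(\mathsf W_1)=0$, It\^o's formula for the time reversal of $\mathsf W$ expresses $\phi(\mathsf W_1)$ as the backward integral $\int_0^1F_\alpha(\mathsf W_1-\mathsf W_\alpha)\,d\mathsf W_\alpha$. By the Burkholder inequality, $\phi(\mathsf W_1)$ is thus a limit in $L^{q'}$ of finite sums of terms
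\[
F_{\alpha''}(\mathsf W_1-\mathsf W_{\alpha''})\,(\mathsf W_{\alpha'}-\mathsf W_\alpha),\qquad0<\alpha<\alpha'<\alpha''\le1\ \text{rational}.
\]
By Lemma \ref{law}, the corresponding sums of terms $F_{\alpha''}(\bar H_{\alpha'',1})\bar H_{\alpha,\alpha'}$ approximate $\phi(\bar H)$ in the norm $\limsup_T(\Av_T|\cdot|^{q'})^{1/q'}$. Apply Lemma \ref{orth} with a rational exponent in $(1,\min\{q,2\}]$. It shows that the average of each such term against $\bar\Delta$ tends to zero. H\"older's inequality gives \eqref{key} for smooth $\phi$. A further approximation in $L^{q'}$ gives it for $|y|^{q-1}\operatorname{sgn}y$. Countably many test functions suffice, so one null set serves for all $q$.

By convexity, $|\beta\bar H-s\bar\Delta|^q\ge|\beta\bar H|^q-qs\,\phi(\beta)\phi(\bar H)\bar\Delta$. Hence \eqref{key} gives
\begin{equation}\label{convex}
\liminf\Av_T|\beta\bar H-s\bar\Delta|^q\ge\E|\beta\mathsf W_1|^q\qquad(s=\tfrac12,1).
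\end{equation}
The case $s=1$ is \eqref{lower}.

For the supremum norm we return to the original time scale and follow Erd\H os and R\'enyi \cite{ER}. Cut $(k,2k]$ into windows of $l=\lfloor\epsilon\log k\rfloor$ indices. The $v_j$ are bounded and $\theta_{2k}-\theta_k\sim\Sigma^2k$. So $\theta$ increases by at least $\Sigma^2l/2$ on at least $ck/l$ of these windows. The corresponding increments of $B'\circ\theta$ are independent, and each exceeds $\Sigma\sqrt{l\log k/2}$ with probability at least $k^{-2/3}$. Almost surely, one of them does so for every large $k$. The Birkhoff sum moves by at most $Cl$ on that window. Since $B'(\tau_j^2)-B'(\theta_j)=O(\sqrt{\log j})$ almost surely,
\[
\limsup_k\frac{|S_k-B'(\tau_k^2)|}{\log k}\ge\tfrac12\big(\Sigma\sqrt{\epsilon/2}-C\epsilon\big),
\]
which is positive for small $\epsilon$.

(iii) Along such a sequence, \eqref{convex} with $s=1$ shows that $\Av_T|\beta\bar H-\bar\Delta|^q\to\E|\beta\mathsf W_1|^q$. It also shows that the part of $[0,T]$ omitted from $\Av_T$ contributes $o(T\log^{q/2}T)$ to the integral of $|\beta H-\Delta|^q$, and hence to that of $|\Delta|^q$. The $L^q(\Av_T)$ norms of $\beta\bar H$ and $\beta\bar H-\bar\Delta$ have the same limit. By \eqref{convex} with $s=\frac12$, the norm of their midpoint has this limit too. Uniform convexity of $L^q$ gives $\Av_T|\bar\Delta|^q\to0$, which completes the proof.
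\end{proof}

\end{document}
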